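\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\title[Continuity of Lyapunov exponents without bunching]{Continuity of
Lyapunov exponents over Anosov diffeomorphisms without bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

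This note proves that the Lyapunov exponents of a smooth two-dimensional
linear cocycle over a volume-preserving Anosov diffeomorphism depend
continuously on the cocycle and on the diffeomorphism. No bunching,
domination or irreducibility is assumed. We also obtain that all three
Lyapunov exponents are continuous on the space of $C^\infty$
volume-preserving Anosov diffeomorphisms of $\T^3$. Both the regularity of
the cocycle and the hyperbolicity of the base matter: continuity fails in
the $C^0$ topology \cite{Bochi}, and over circle rotations it fails even in
the $C^\infty$ topology \cite{WY}.

For products of independent matrices, continuity was proved under
irreducibility in \cite{FK}, in dimension two in \cite{BV}, and in general
in \cite{AEV}; see \cite{Bar} for a recent quantitative version. For
cocycles over hyperbolic maps, the closest earlier result is the theorem of
Backes, Brown and Butler \cite{BBB}. It gives continuity among H\"older
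$\GL(2,\R)$-cocycles that are \emph{fiber-bunched}, meaning that their
non-conformality is dominated by the hyperbolicity of the base. Under the
same condition, it covers derivatives of Anosov diffeomorphisms along
two-dimensional unstable bundles. Later work gives H\"older continuity at
typical bunched cocycles \cite{DKP}, and weakens the hypothesis to
non-uniform bunching together with one uniform holonomy \cite{FM}. Without
bunching, there are discontinuity points in the H\"older topology over
shifts \cite{BV,But,MS}. Avila, Eskin and Viana \cite[Section~1]{AEV}
single out the role of bunching as one of the outstanding open questions of
the subject. We show that, for smooth two-dimensional cocycles and the
volume measure, it can be dispensed with.

Bunching provides invariant holonomies, and we have to do without them. We
follow instead whole sections over pieces of stable and unstable leaves,
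and show that their roughness satisfies a geometric drift condition. The
main estimate is then written in the weighted form used by Hairer and Mattingly
\cite{HM} to prove Harris' theorem. The Lyapunov function is given a weight
$\beta$, chosen so that the additive error in the drift condition is paid
for by the mass lost on one of its level sets. Other ingredients have
well-known ancestors. Polynomial approximation under iteration goes back to
Yomdin \cite{Yom}, and was used on projective bundles to study exponents of
surface diffeomorphisms in \cite{BCS}. Drift conditions were derived from
sublevel estimates in \cite{EM}, and are central to \cite{AEV}. The
reduction to a cocycle with two continuous invariant line fields follows
the scheme of \cite{FK,AV,BBB}.

\section{Setting and main result}

We fix a compact connected manifold $M$ with a smooth positive probability
measure $m$, and an integer $D\ge2$. Given an ergodic $m$-preserving
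diffeomorphism $f$ and a continuous map $A\colon M\to\GL(D,\C)$, we write
\[
A^n(z)=A(f^{n-1}z)\cdots A(z)\;,\qquad A^{-n}(z)=A^n(f^{-n}z)^{-1}\;.
\]
The Lyapunov exponents of this cocycle with respect to $m$ are denoted by
$\lambda_1(f,A)\ge\dots\ge\lambda_D(f,A)$. Our first assumption concerns
the base.

\begin{assumption}\label{ass:base}
The map $f$ is a $C^\infty$ Anosov diffeomorphism preserving $m$.
\end{assumption}

Such a map is ergodic \cite{Ano}. The second assumption is empty when
$D=2$, where one takes $G=0$. We include it in order to cover derivative
cocycles.

\begin{assumption}\label{ass:fibre}
The map $A$ is $C^\infty$. There are a continuous invariant splitting
$\C^D=F(z)\oplus G(z)$ with $\dim F=2$ and an integer $n\ge1$ such that
\[
\|A^n(z)|_{G}\|\;\|(A^n(z)|_{F})^{-1}\|\le1/2\qquad\text{for all }z\in M\;.
\]
\end{assumption}

Nothing is assumed about the action of $A$ inside $F$. We give the
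$C^\infty$ topology to the set of pairs $(g,B)$, where $g$ satisfies
Assumption~\ref{ass:base} and $B\in C^\infty(M,\GL(D,\C))$.

\begin{theorem}\label{thm:main}
Under Assumptions~\ref{ass:base} and~\ref{ass:fibre}, the functions
$\lambda_1$ and $\lambda_2$ are continuous at $(f,A)$. In particular, they
are continuous everywhere when $D=2$.
\end{theorem}

\begin{corollary}
\textup{(i)} The Lyapunov exponents of $Df$ are continuous on the space of
$C^\infty$ volume-preserving Anosov diffeomorphisms of $\T^3$. The same
holds for those of $\T^4$ whose unstable bundle has dimension two.

\textup{(ii)} If $f$ satisfies Assumption~\ref{ass:base}, the Lyapunov
exponent of the Schr\"odinger cocycle
$\bigl(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\bigr)$ is a
continuous function of $(E,v)\in\R\times C^\infty(M,\R)$.
\end{corollary}

\begin{proof}
Part (ii) is a special case of the theorem. For (i), apply it to $Df$ if
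the unstable bundle has dimension two, with $F$ and $G$ the complexified
unstable and stable bundles. Apply it likewise to $Df^{-1}$ if the stable
bundle has dimension two. On $\T^3$, the remaining exponent is minus the
sum of the other two.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} does not contain the result of \cite{BBB}, which
allows H\"older cocycles and general equilibrium states. We also make no
claim about bundles of rank three or more without a dominated splitting.
\end{remark}

\section{A Lyapunov function for sections over the leaves}

In this section, $(g,B)$ ranges over a small neighbourhood of $(f,A)$, and
all constants are uniform in it. We choose a smooth Riemannian metric and
constants $\theta<1<\Lambda$ such that $\|B^{\pm1}\|\le\Lambda$, while $g$
and $g^{-1}$ contract the stable and unstable leaves of $g$, respectively,
by the factor $\theta$. We then fix an integer $r\ge2$ and a number
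$\sigma\in(0,1]$ with
\begin{equation}\label{e:r}
\Lambda^2\theta^{r/2}<1\;,\qquad \Lambda^{2\sigma}\theta^{1/(4r)}<1\;.
\end{equation}
The closed balls of radius $\rho$ in the leaves of $g$ are written
$W^s_\rho(z)$ and $W^u_\rho(z)$, and
$W^*_\rho(X)=\bigcup_{z\in X}W^*_\rho(z)$. Averages with respect to leaf
volume are written $\avg$.

We use three standard facts \cite{Ano,HPS,KH}. First, the leaves are
smooth. After multiplying the metric by a large constant, their exponential
maps are charts on balls of radius $3$. These charts have uniformly bounded
derivatives up to any fixed order, and depend continuously on $(g,z)$.

Second, the holonomies of both foliations have bounded Jacobians, and in
local product coordinates $m$ is comparable to the product of the leaf
volumes. Hence there is $C_0$ such that, for $\rho\le1$, $*\in\{s,u\}$,
$\Phi\ge0$ and $X,X'\subset M$,
\begin{gather}
C_0^{-1}\int\Phi\,dm\le\int\Bigl(\avg_{W^*_\rho(w)}\Phi\Bigr)\,m(dw)
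\le C_0\int\Phi\,dm\;,\label{e:avg}\\
m(X\cap X')\le C_0\,m\bigl(W^s_{1/2}(X)\bigr)\,
m\bigl(W^u_{1/2}(X')\bigr)\;,\label{e:prod}\\
\vol(X)\le C_0\,m\bigl(W^s_{1/2}(X)\bigr)
\qquad\text{if }X\subset W^u_1(z)\;.\label{e:sat}
\end{gather}

Third, the splitting of Assumption~\ref{ass:fibre} is H\"older continuous,
and it persists as a splitting $F_B\oplus G_B$ depending continuously on
$(g,B)$. Let $P_B$ be the orthogonal projection onto $F_B$, and $Q_B$ the
orthogonal projection with kernel $G_B$. By the $C^r$ section theorem,
$P_B$ is uniformly $C^r$ along unstable leaves and $Q_B$ is uniformly $C^r$
along stable leaves. When $D=2$, both are the identity.

We also need the Remez inequality \cite{BG}. If $p$ is a vector-valued
polynomial of degree less than $r$ and $Q$ is a Euclidean ball, then
\begin{equation}\label{e:remez}
\vol\bigl\{v\in Q:|p(v)|<\tau\sup\nolimits_{2Q}|p|\bigr\}
\le C\tau^{1/r}\vol(Q)\qquad\text{for all }\tau>0\;,
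\end{equation}
where $C$ depends only on $r$ and the dimensions.

A \emph{section} is a nowhere vanishing $C^r$ map $x$ from a piece of
unstable leaf to the $D\times D$ matrices, which carry the Hilbert--Schmidt
norm $|\cdot|$. Its image under the cocycle is
\[
(B_*x)(z)=B(g^{-1}z)\,x(g^{-1}z)\;.
\]
We write $\|x\|_z=\sum_{i\le r}\sup|D^ix|/i!$ for its $C^r$ norm on
$W^u_1(z)$, computed in the chart centred at $z$.

\begin{lemma}\label{lem:LY}
There is a constant $C$, independent of $n$, such that
\[
\|B_*^nx\|_{g^nz}\le C\Lambda^n
\Bigl(\sup_{W^u_{\theta^n}(z)}|x|+\theta^{rn}\|x\|_w\Bigr)
\qquad\text{whenever }W^u_{\theta^n}(z)\subset W^u_1(w)\;.
\]
\end{lemma}

\begin{proof}
Let $h_j$ be the map $g^{-j}$ read in the charts centred at $g^nz$ and
$g^{n-j}z$. It sends the unit ball into the ball of radius $\theta^j$, and
$|D^ih_j|\le C\theta^j$ for $1\le i\le r$. This is clear for $i=1$. For
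$i\ge2$ it follows by induction on $i$, since the chain rule gives
$|D^ih_{j+1}|\le(\theta+C\theta^j)|D^ih_j|+C\theta^{2j}$.

The section $B_*^nx$ is obtained by multiplying $x\circ g^{-n}$ by the
functions $B\circ g^{-j}$, $1\le j\le n$. By the Leibniz rule, this
multiplies the norm by at most $\prod_j(\Lambda+C\theta^j)\le C\Lambda^n$.
Next, $x\circ h_n$ is the composition of $v\mapsto x(\theta^nv)$ with
$\theta^{-n}h_n$, which is a self-map of the unit ball with bounded $C^r$
norm. It remains to apply to $v\mapsto x(\theta^nv)$ the interpolation
inequality $\|y\|_{C^r}\le C(\sup|y|+\sup|D^ry|)$.
\end{proof}

We measure the roughness of the direction of a section in two ways:
\[
Y(z,x)=\bigl\|x/|x|\bigr\|_z\;,\qquad
Z(z,x)=\inf\bigl\{\|cx\|_z:|cx|\ge1\text{ on }W^u_1(z)\bigr\}\;,
\]
where $c$ ranges over positive $C^r$ scalar functions. One has
$1\le Z\le Y$, and $Y$ is bounded on every sublevel set of $Z$. Moreover,
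with suprema and infima taken over $W_1^u(z)$,
\begin{equation}\label{e:moser}
\sup|x|\le C_1\inf|x|\quad\Longrightarrow\quad
Y(z,x)\le C(C_1)\,\|x\|_z/\inf|x|\;.
\end{equation}
To see this, normalise $\inf|x|=1$ and insert the interpolation bounds
$|D^ix|\le C\|x\|_z^{i/r}$ into the chain rule for $x/|x|$. The function
$Z^\sigma$ is our Lyapunov function.

\begin{lemma}\label{lem:drift}
There are constants $\gamma_N\to0$ and $K_N<\infty$ such that, for all
large $N$, with $\rho=\theta^{N/2}$, and for every section $x$ on
$W^u_1(w)$,
\[
\avg_{z\in W^u_\rho(w)}Z(g^Nz,B_*^Nx)^\sigma
\le\gamma_N\,Z(w,x)^\sigma+K_N\;.
\]
\end{lemma}

\begin{proof}
The left-hand side does not change if $x$ is multiplied by a positive
function. It is therefore enough to assume $|x|\ge1$ and to prove the bound
with $\|x\|_w$ in place of $Z(w,x)$. Write $U_z=W^u_{\rho^2}(z)$. Since
$|B_*^Nx|\ge\Lambda^{-N}\inf_{U_z}|x|$ on $W^u_1(g^Nz)$,
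Lemma~\ref{lem:LY} gives
\begin{equation}\label{e:Z}
Z(g^Nz,B_*^Nx)\le C\Lambda^{2N}
\Bigl(\frac{\sup_{U_z}|x|}{\inf_{U_z}|x|}+\rho^{2r}\|x\|_w\Bigr)\;.
\end{equation}
This is always at most $C\Lambda^{2N}\|x\|_w$.

On $W^u_{2\rho}(w)$, the section $x$ is within $C\rho^r\|x\|_w$ of its
Taylor polynomial $p$ of degree $r-1$. Let $S$ be the supremum of $|p|$ on
this ball. The gradient of $p$ is at most $CS/\rho$ there, so $p$ varies by
at most $C\rho S$ on $U_z$. By \eqref{e:remez}, one has
$|p(z)|\ge\rho^{1/2}S$ except on a proportion $C\rho^{1/(2r)}$ of
$W^u_\rho(w)$. For such $z$ and large $N$, we get
$\sup_{U_z}|p|\le2\inf_{U_z}|p|$, so that the ratio in \eqref{e:Z} is at
most $2+C\rho^r\|x\|_w$. The average is thus bounded by
\[
C\Lambda^{2N\sigma}
\bigl(1+(\rho^{r\sigma}+\rho^{1/(2r)})\|x\|_w^\sigma\bigr)\;,
\]
and the claim follows from \eqref{e:r}.
\end{proof}

\begin{remark}\label{rem:dual}
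The adjoint cocycle $A(f^{-1}z)^*$ over $f^{-1}$ satisfies both
assumptions, with $G^\perp$ in the role of $F$, and it has the same
exponents. Everything above therefore applies to sections $\phi$ over
\emph{stable} leaves, whose image is $z\mapsto\phi(gz)B(z)$.
\end{remark}

\section{Proof of the main theorem}

The function $\lambda_1(g,B)=\inf_nn^{-1}\int\log\|B^n\|\,dm$ is upper
semicontinuous. The sum $\lambda_1+\lambda_2=\int\log|\det B|_{F_B}|\,dm$
is continuous. From now on, $\lambda_i$ stands for $\lambda_i(f,A)$. If the
theorem fails, there is therefore a sequence
\begin{equation}\label{e:contra}
(g_k,B_k)\to(f,A)\;,\qquad\lambda_1(g_k,B_k)\to\lambda<\lambda_1\;.
\end{equation}
Since $2\lambda\ge\lambda_1+\lambda_2$, we have $\lambda_1>\lambda_2$. Let
$F=E_1\oplus E_2$ be the corresponding measurable Oseledets splitting. We
usually write $(g,B)$ for $(g_k,B_k)$.

We first show that the images of $B^n$ spend a positive fraction of the
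time near $E_2$, and deduce that $E_1$ and $E_2$ are continuous. Each stay
near $E_2$ begins with a passage through the region between the two lines.
Such a passage requires a rare event in the past, together with an event in
the future. The weighted estimate shows that the probabilities of these
future events have a bounded sum over all lengths of the stay. By
\eqref{e:prod}, this leads to a contradiction.

\subsection{Limits of sections}

Set $x_n=B_*^nP_B$. This function is defined on all of $M$ and has range in
$F_B$. By Lemma~\ref{lem:drift}, \eqref{e:avg} and the invariance of $m$,
\[
\int Z(z,x_{n+N})^\sigma\,dm\le
C_0\gamma_N\int Z(z,x_n)^\sigma\,dm+C_0K_N\;.
\]
Taking $C_0\gamma_N\le1/2$, we conclude that
\begin{equation}\label{e:moment}
\sup_{k,n}\int Z(z,x_n)^\sigma\,dm<\infty\;.
\end{equation}

Consider pairs $(z,u)$, where $u$ is a continuous matrix function on
$W^u_1(z)$ with $|u|=1$. We use the topology of uniform convergence in the
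leaf charts. The cocycle acts on pairs by
$(z,u)\mapsto(gz,B_*u/|B_*u|)$, and this action is jointly continuous in
$(z,u)$ and $(g,B)$. Let $\nu_k$ be the law of $(z,x_n/|x_n|)$ when $z$ has
law $m$ and $n$ is independent and uniform in $\{0,\dots,n_k-1\}$. Then
\[
\int\log|B(z)u(z)|\,d\nu_k=\frac1{n_k}\int\log\frac{|x_{n_k}|}{|x_0|}\,dm\;,
\]
and we choose $n_k\to\infty$ so that this is within $1/k$ of
$\lambda_1(g_k,B_k)$.

By \eqref{e:moment} and the Arzel\`a--Ascoli theorem, the $\nu_k$ are
tight. Passing to a subsequence, they converge to a measure $\nu$. This
measure is invariant under the action of $(f,A)$, projects to $m$, and
satisfies $\int\log|A(z)u(z)|\,d\nu=\lambda$. Almost surely under $\nu$,
the function $u$ is $C^{r-1}$ and has range in $F$.

\begin{lemma}\label{lem:type}
For $\nu$-almost every $(z,u)$ there is a \emph{type} $i\in\{1,2\}$ with
the following properties.
\begin{itemize}
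\item[(a)] For every $w\in W^u_1(z)$, one has
$n^{-1}\log|A^{-n}(w)u(w)|\to-\lambda_i$.
\item[(b)] For almost every $w\in W^u_1(z)$, the range of $u(w)$ is
$E_i(w)$.
\end{itemize}
Type $2$ has probability
$\eta=(\lambda_1-\lambda)/(\lambda_1-\lambda_2)$.
\end{lemma}

\begin{proof}
If $u(z)$ has non-zero components along both $E_1(z)$ and $E_2(z)$, the
ratio of their norms tends to infinity along the forward orbit. By
Poincar\'e recurrence, this has probability zero. So the range of $u(z)$ is
$E_i(z)$ for some $i$, and (a) holds at $w=z$. The ergodic theorem gives
$\lambda=(1-\eta)\lambda_1+\eta\lambda_2$.

In the natural extension of $\nu$, the pair $(z,u)$ has a backward orbit
$(f^{-j}z,u_j)$, and for $w\in W^u_1(z)$,
\[
-\log|A^{-n}(w)u(w)|=\sum_{j=1}^n\log|A(f^{-j}w)\,u_j(f^{-j}w)|\;.
\]
The Lipschitz constants of the $u_j$ form a stationary sequence, so
$\theta^j\operatorname{Lip}(u_j)\to0$ along a set of $j$ of density one.
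The summands are bounded, and hence their Ces\`aro limit does not depend on
$w$. This proves (a).

Now draw $(z,u)$ from $\nu_k$, and then $w$ uniformly from $W^u_1(z)$.
Since $x_n$ is defined on all of $M$, \eqref{e:avg} shows that the law of
$(w,u(w))$ is at most $C_0$ times the law of $(z,u(z))$. This inequality
passes to $\nu$. So, almost surely, $w$ is Oseledets regular and the range
of $u(w)$ is $E_1(w)$ or $E_2(w)$. By (a), it is $E_i(w)$.
\end{proof}

\subsection{Regularity of the Oseledets splitting}

\begin{proposition}\label{prop:holder}
Under \eqref{e:contra}, the line fields $E_1$ and $E_2$ agree almost
everywhere with H\"older continuous invariant line fields that are distinct
at every point.
\end{proposition}

\begin{proof}
We have $\eta>0$, and by ergodicity the part of $\nu$ of type $2$ projects
to $\eta m$. So there is a pair of type $2$ over almost every $z$. The same
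construction for the constant sequence $(f,A)$ gives a pair of type $1$
over almost every $z$. Hence $E_1$ and $E_2$ agree almost everywhere on
$W^u_1(z)$ with $C^{r-1}$ line fields. These are distinct at every point of
$W^u_1(z)$, by Lemma~\ref{lem:type}(a).

The adjoint cocycles of Remark~\ref{rem:dual} also satisfy
\eqref{e:contra}. The same conclusion therefore holds on $W^s_1(z)$ for the
adjoint Oseledets lines $(E_2\oplus G)^\perp$ and $(E_1\oplus G)^\perp$.
These determine $E_2$ and $E_1$ through the map $L\mapsto F\cap L^\perp$.
This map is a bi-Lipschitz bijection from lines in $G^\perp$ to lines in
$F$, and it depends H\"older continuously on the base point.

Let $\Pi(z)$ be $P_A(z)$ followed by the projection onto $E_1(z)$ along
$E_2(z)$. By the above, both
\[
b(z)=\|\Pi\|_{C^{r-1}(W^u_1(z))}\qquad\text{and}\qquad
H(z)=\operatorname*{ess\,sup}_{W^s_1(z)}|\Pi|
\]
are finite almost everywhere. We claim that $b$ is essentially bounded. One
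has
\[
\Pi(f^nz)=A^n(z)\,\Pi(z)\,A^n(z)^{-1}P_A(f^nz)\;.
\]
With $\rho=\theta^n$, the proof of Lemma~\ref{lem:LY} thus gives
\begin{equation}\label{e:Pi}
b(f^nz)\le C\Lambda^{2n}
\Bigl(\sup_{W^u_\rho(z)}|\Pi|+\rho^{r-1}b(z)\Bigr)\;.
\end{equation}

For almost every $w$, the value $|\Pi(w)|$ is at most the essential
supremum of $|\Pi|$ on $W^s_{1/2}(w)$. For such $w$, the inequality
$|\Pi(w)|>T$ implies $H>T$ on $W^s_{1/2}(w)$. By \eqref{e:sat}, for almost
every $z$,
\[
\vol\{w\in W^u_\rho(z):|\Pi(w)|>T\}\le C_0\,m(H>T)\;.
\]
We can therefore choose $T=T_n$ such that $|\Pi|\le T_n$ on at least half
of $W^u_\rho(z)$, for almost every $z$. Approximating $\Pi$ by its Taylor
polynomial of degree $r-2$ and using \eqref{e:remez}, we obtain
\[
\sup_{W^u_\rho(z)}|\Pi|\le C\bigl(T_n+\rho^{r-1}b(z)\bigr)\;,
\]
with $C$ independent of $n$. Since $\Lambda^2\theta^{r-1}<1$, inserting
this into \eqref{e:Pi} with $n$ large gives $b\circ f^n\le b/2+C'$. As $b$
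is finite and $b\circ f^n$ has the same law as $b$, it follows that
$b\le2C'$ almost everywhere.

Thus the angle between $E_1$ and $E_2$ is bounded below, and both are
uniformly Lipschitz along almost every unstable leaf, up to null sets. The
same argument for the adjoint shows that they are uniformly H\"older along
almost every stable leaf. By Fubini's theorem in local product coordinates,
they satisfy a H\"older bound for almost every pair of nearby points. They
therefore have H\"older versions. Invariance and the lower bound on the
angle extend to all of $M$ by continuity.
\end{proof}

We use these versions from now on. Let $e_i$ be a unit vector in $E_i$, and
let $e_1^*,e_2^*$ be the dual covectors vanishing on $G$. Set
$\kappa_i=|Ae_i|$, which is a positive H\"older function. For a matrix $x$
with range in $F_B(z)$ and a matrix $\phi$ vanishing on $G_B(z)$, define
\[
|x|_i=|e_i^*x|\;,\qquad|\phi|_i=|\phi e_i|\;,\qquad
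\ell(x)=\frac{|x|_1}{|x|_2}\;,\qquad
\ell^*(\phi)=\frac{|\phi|_2}{|\phi|_1}\;.
\]
These do not depend on the choice of the $e_i$. For large $k$, one has
$|x|\asymp|x|_1+|x|_2$ and $|\phi|\asymp|\phi|_1+|\phi|_2$. Moreover, there
is $\delta=\delta_k\to0$ such that, for $x$ over $z$ and $\phi$ over $gz$,
\begin{equation}\label{e:step}
|B(z)x|_i=\kappa_i(z)|x|_i+O(\delta|x|)\;,\qquad
|\phi B(z)|_i=\kappa_i(z)|\phi|_i+O(\delta|\phi|)\;.
\end{equation}
If $x$ and $\phi$ lie over the same point, then
$\phi x=(\phi e_1)(e_1^*x)+(\phi e_2)(e_2^*x)+O(\delta|\phi||x|)$. Hence
\begin{equation}\label{e:pair}
|\ell(x)-\ell^*(\phi)|\le\frac{|\phi x|}{|\phi|_1|x|_2}
+C\delta\,(1+\ell(x))(1+\ell^*(\phi))\;.
\end{equation}

\subsection{The weighted estimate}

In this subsection all sections are over stable leaves and vanish on $G_B$.
The quantities $Y$ and $Z$ refer to stable balls. We write $h=g^{-N}$ and
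$\rho=\theta^{N/2}$, and we denote the $N$-step image of $\phi$ by
$\phi'(z)=\phi(g^Nz)B^N(z)$. By \eqref{e:step}, for every $N$ there is
$\eps_0=\eps_0(N)\in(0,1)$ such that, for large $k$,
\begin{equation}\label{e:eps0}
\ell^*(\phi(g^jz))\le\eps_0\quad\Longrightarrow\quad
\ell^*\bigl(\phi(g^jz)B^j(z)\bigr)\le1\qquad(0\le j\le N)\;.
\end{equation}
The next lemma says that a section cannot become rough while $\ell^*$ is
small on it.

\begin{lemma}\label{lem:quiet}
If $N$ is large, and then $R$ and $k$ are large, the following holds. If
$Y(w,\phi)\le R$ and $\ell^*(\phi)\le\eps_0$ on $W^s_1(w)$, then
$Y(hz,\phi')\le R$ for all $z\in W^s_\rho(w)$.
\end{lemma}

\begin{proof}
We may assume $|\phi|=1$. Let $v\in W^s_1(hz)$, so that
$g^Nv\in W^s_1(w)$. By \eqref{e:step} and \eqref{e:eps0}, for $k$ large
depending on $N$,
\[
|\phi'(v)|\asymp|\phi'(v)|_1\asymp\prod_{j<N}\kappa_1(g^jv)\;,
\]
with constants independent of $N$. Since $\log\kappa_1$ is H\"older and $g$
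contracts stable leaves, we get $\sup|\phi'|\le C_1\inf|\phi'|$ on
$W^s_1(hz)$, with $C_1$ independent of $N$. Also $|\phi'|\ge\Lambda^{-N}$.
By \eqref{e:moser} and Lemma~\ref{lem:LY},
\[
Y(hz,\phi')\le C\Lambda^{2N}(1+\theta^{rN}R)\;.
\]
This is at most $R$ once $C\Lambda^{2N}\theta^{rN}\le1/2$ and
$R\ge2C\Lambda^{2N}$.
\end{proof}

We now fix $N$ so large that Lemmas~\ref{lem:drift} and~\ref{lem:quiet}
apply, $\rho\le1/2$ and $C_0\gamma_N\le1/4$. This fixes $\eps_0$. We then
fix $R$ so large that Lemma~\ref{lem:quiet} applies and $Y>R$ implies
$Z^\sigma\ge4C_0K_N$.

Let $\phi_0$ be a continuous matrix function on $M$ that vanishes on $G_B$
and is a section over every stable leaf. Suppose that $Y(z,\phi_0)$ is
bounded uniformly in $z$ and $k$. Define $\phi_{t+1}=\phi_t'$ and
$\ell_t=\ell^*(\phi_t)$. We follow orbits of $h$, and remove an orbit at
time $t$ if it lies in the set
\[
\cH_t=\bigl\{z:\ell_t(z)\ge\eps_0/2\text{ and }
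\ell_t\ge\eps_0\text{ somewhere on }W^s_{1/2}(z)\bigr\}\;.
\]
The surviving points are given by $\cS_0=M$ and
$\cS_{t+1}=h(\cS_t\setminus\cH_t)$. The measures of the sets
$\cS_t\cap\cH_t$ clearly add up to at most one. We need a similar bound
after these sets have been thickened along stable leaves.

\begin{proposition}\label{prop:weighted}
There is a constant $C$, independent of $k$, such that for large $k$,
\[
\sum_{t\ge0}m\bigl(W^s_{1/2}(\cS_t\cap\cH_t)\bigr)\le C\;.
\]
\end{proposition}

\begin{proof}
Set $V_t(w)=Z(w,\phi_t)^\sigma$ if $Y(w,\phi_t)>R$, and $V_t(w)=0$
otherwise. Define
\begin{gather*}
I_t=\int_{W^s_1(\cS_t)}V_t\,dm\;,\\
\cC_t=\bigl\{w\in W^s_1(\cS_t):Y(w,\phi_t)\le R\text{ and }
\ell_t\ge\eps_0\text{ somewhere on }W^s_1(w)\bigr\}\;.
\end{gather*}
The set $\cC_t$ plays the role of the small set in Harris' theorem. A point
of $W^s_{1/2}(\cS_t\cap\cH_t)$ lies in $W^s_1(\cS_t)$, and it either
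belongs to $\cC_t$ or has $V_t\ge1$. It is therefore enough to bound
$\sum_t(m(\cC_t)+I_t)$.

\smallskip\noindent\emph{Drift.}
We claim that there is a constant $K$ such that, for all $w$ in
$W^s_1(\cS_t)$,
\[
C_0\avg_{z\in W^s_\rho(w)}V_{t+1}(hz)\le
\tfrac12V_t(w)+K\,\mathbf 1_{\cC_t}(w)\;.
\]
If $Y(w,\phi_t)>R$, this follows from Lemma~\ref{lem:drift} and the choice
of $N$ and $R$. If $w\in\cC_t$, it follows from the same lemma, with
$K=C_0(\gamma_NR^\sigma+K_N)$. In the remaining case, the left-hand side
vanishes by Lemma~\ref{lem:quiet}.

Now $I_{t+1}=\int\Phi\,dm$ with
$\Phi=(V_{t+1}\mathbf 1_{W^s_1(\cS_{t+1})})\circ h$. The function $\Phi$
vanishes outside $W^s_{\rho^2}(\cS_t)$, so its average over $W^s_\rho(w)$
vanishes unless $w\in W^s_1(\cS_t)$. By \eqref{e:avg},
\begin{equation}\label{e:I}
I_{t+1}\le\tfrac12I_t+K\,m(\cC_t)\;.
\end{equation}

\smallskip\noindent\emph{Loss of mass.}
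Let $w\in\cC_t$. The function $\phi_t/|\phi_t|$ is $CR$-Lipschitz on
$W^s_1(w)$. Since $E_1$ and $E_2$ are continuous, $\min(\ell_t,1)$ has a
modulus of continuity there that does not depend on $k$, $t$ or $w$. It
reaches the value $\eps_0$ at some point of this ball. Hence there is a
constant $c>0$ such that $W^s_1(w)\cap\cH_t$ contains a ball
$W^s_{2c}(w')$.

Choose $L\ge1$ with $2\theta^{NL}<c$, and set
\[
X_t=W^s_2(\cS_t)\setminus h^{-L}W^s_2(\cS_{t+L})\;.
\]
Every point of $h^{-L}W^s_2(\cS_{t+L})$ is within leaf distance $c$ of
$\cS_t\setminus\cH_t$. So $W^s_c(w')$ is contained in $X_t$, and $X_t$
fills a fixed proportion of $W^s_1(w)$. By \eqref{e:avg}, there is a
constant $\alpha>0$ such that $m(X_t)\ge L\alpha\,m(\cC_t)$.

Since $h^{-L}W^s_2(\cS_{t+L})\subset W^s_2(\cS_t)$, the averaged mass
$a_t=L^{-1}\sum_{j<L}m(W^s_2(\cS_{t+j}))$ satisfies
$a_t-a_{t+1}=m(X_t)/L$. Therefore
\begin{equation}\label{e:a}
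a_{t+1}\le a_t-\alpha\,m(\cC_t)\;.
\end{equation}

\smallskip\noindent\emph{Choice of the weight.}
As in \cite{HM}, we take $\beta=\alpha/(2K)$. Adding $\beta$ times
\eqref{e:I} to \eqref{e:a} gives
\[
a_{t+1}+\beta I_{t+1}\le a_t+\beta I_t
-\frac\alpha2\,m(\cC_t)-\frac\beta2\,I_t\;.
\]
Since $a_0\le1$ and $I_0$ is bounded uniformly in $k$, summing over $t$
completes the proof.
\end{proof}

\subsection{End of the proof}

Let $\psi=\log(\kappa_1/\kappa_2)$ and $\chi=(\lambda_1-\lambda_2)/2$, so
that $\int\psi\,dm=2\chi$. By the ergodic theorem for $f$, there is $J$
such that
\[
\Psi=\Bigl|\frac1J\sum_{j=1}^J\psi\circ g^{-j}-2\chi\Bigr|
\]
has integral less than $\chi\eta/2$ for $g=f$, and hence for $g=g_k$ with
$k$ large. Let $\Omega$ be the set on which all Birkhoff averages of $\Psi$
under $g^{-J}$ are at most $\chi$. The maximal ergodic theorem gives
$m(\Omega)\ge1-\eta/2$. With $C_2=J(\chi+\sup|\psi|)$, we have
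\begin{equation}\label{e:Omega}
\sum_{i=1}^j\psi(g^{-i}z)\ge\chi j-C_2
\qquad\text{for all }z\in\Omega\text{ and }j\ge0\;.
\end{equation}

Let $\eps>0$ be small, depending on $\eps_0$ and $C_2$ but not on $k$.
Choose a smooth matrix function $\tilde\Pi$ within $\eps$ of the continuous
projection $e_1e_1^*$, and set $\phi_0=\tilde\Pi Q_B$. Then
Proposition~\ref{prop:weighted} applies, and $|\phi_0-e_1e_1^*|\le2\eps$
for large $k$. Define
\[
\cD_n=\{z\in\Omega:\ell(x_n(z))<\eps\}\;,\qquad
\cM_n=\{z:\eps_0/4\le\ell(x_n(z))\le2\}\;.
\]

\begin{lemma}\label{lem:track}
If $\eps$ is small and then $k$ is large, the following holds for all $n$.
For every $z\in\cD_n$ there is $t\le n/N$ such that
$h^tz\in\cS_t\cap\cH_t\cap\cM_{n-Nt}$.
\end{lemma}

\begin{proof}
For $0\le j\le n$, set
\[
z_j=g^{-j}z\;,\quad x^j=x_{n-j}(z_j)\;,\quad
\phi^j=\phi_0(z)B^j(z_j)\;,\quad
d_j=\frac{|\phi^jx^j|}{|\phi^j|_1|x^j|_2}\;.
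\]
The product $\phi^jx^j$ does not depend on $j$, and
$\phi^{Nt}=\phi_t(h^tz)$. By the choice of $\phi_0$, both $d_0$ and
$\ell^*(\phi^0)$ are at most $C\eps$.

Let $t\le\infty$ be the first time at which $h^tz\in\cH_t$. For $t'<t$ we
have $\ell_{t'}(h^{t'}z)<\eps_0$. So \eqref{e:eps0} gives
$\ell^*(\phi^j)\le1$ for all $j\le\min(n,Nt)$. We claim that, in the same
range,
\begin{equation}\label{e:track}
d_j\le Ce^{C_2}\eps\;,\qquad|\ell(x^j)-\ell^*(\phi^j)|\le\eps_0/4\;.
\end{equation}
This is clear for $j=0$. Suppose that it holds up to $j-1$. Then
$\ell(x^i)\le2$ for $i<j$. By \eqref{e:step}, $\ell(x^j)$ is bounded by a
constant, and for $1\le i\le j$,
\[
|\phi^i|_1=e^{O(\delta)}\kappa_1(z_i)\,|\phi^{i-1}|_1\;,\qquad
|x^i|_2=e^{O(\delta)}\kappa_2(z_i)^{-1}|x^{i-1}|_2\;.
\]
Hence $d_j\le d_0\exp\bigl(C\delta j-\sum_{i=1}^j\psi(z_i)\bigr)$. Once
$C\delta\le\chi$, the first bound in \eqref{e:track} follows from
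\eqref{e:Omega}. The second then follows from \eqref{e:pair} if $\eps$ and
$\delta$ are small.

Now $x^n=P_B(z_n)$, while $\phi^n$ vanishes on $G_B(z_n)$. So
$|\phi^nx^n|\asymp|\phi^n|$, and $d_n$ is bounded below by a positive
constant independent of $\eps$, $n$ and $k$. For small $\eps$,
\eqref{e:track} therefore forces $Nt<n$. Finally,
$\eps_0/2\le\ell^*(\phi^{Nt})\le1$, so \eqref{e:track} gives
$h^tz\in\cM_{n-Nt}$.
\end{proof}

By Lemma~\ref{lem:track}, the invariance of $m$ and \eqref{e:prod},
\[
m(\cD_n)\le C_0\sum_{t\le n/N}m\bigl(W^s_{1/2}(\cS_t\cap\cH_t)\bigr)\,
m\bigl(W^u_{1/2}(\cM_{n-Nt})\bigr)\;.
\]
We average over $n<n_k$ and use Proposition~\ref{prop:weighted} to get
\begin{equation}\label{e:final}
\frac1{n_k}\sum_{n<n_k}m(\cD_n)\le
C\,\nu_k\bigl\{\eps_0/4\le\ell(u(w))\le2
\text{ for some }w\in W^u_1(z)\bigr\}\;,
\end{equation}
with $C$ independent of $k$.

By Lemma~\ref{lem:type}(b) and Proposition~\ref{prop:holder},
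$\nu$-almost surely the function $\ell(u)$ is identically $\infty$ (type
$1$) or identically $0$ (type $2$). The event on the right of
\eqref{e:final} is thus closed and $\nu$-null, and the right-hand side
tends to $0$. The left-hand side is at least
$\nu_k\{\ell(u(z))<\eps\}-\eta/2$. The event here is open and has
$\nu$-measure $\eta$, so the lower limit of the left-hand side is at least
$\eta/2>0$. This contradiction rules out \eqref{e:contra} and proves
Theorem~\ref{thm:main}.\qed

\end{document}
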